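\documentclass{amsart}

\usepackage{amssymb,mathtools}
\usepackage{enumerate}
\usepackage[hidelinks]{hyperref}

\newcommand{\C}{\mathbb C}
\newcommand{\N}{\mathbb N}
\newcommand{\U}{\mathcal U}
\newcommand{\qd}{\operatorname{qd}}
\newcommand{\her}{\operatorname{her}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\sa}{\mathrm{sa}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}

\title{Quadratic dimension and uniform property \(\Gamma\)}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We attach to each unital \(C^*\)-algebra with traces a number, its
quadratic dimension, which for an ASH algebra is at most the growth ratio
\(\dim/\mathrm{rank}^2\). We prove that a separable unital nuclear
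\(C^*\)-algebra with traces and without finite-dimensional representations
has uniform property \(\Gamma\) if and only if its quadratic dimension is
zero. This removes the ASH hypothesis from a theorem of Kessinger and Toms
and turns their sufficient condition into a characterization. It follows
that finite real rank, finite stable rank and finite radius of comparison
each imply uniform property \(\Gamma\) for these algebras. We also obtain
uniform property \(\Gamma\) for the crossed product of every free action of
a countably infinite amenable group on a compact metrizable space. An ASH
algebra with a Bauer trace simplex shows that the underlying estimate is
sharp up to a constant.
\end{abstract}

\maketitle

\section{Introduction}

Uniform property \(\Gamma\), introduced in \cite{CETWW}, asks for
approximately central projections which divide all traces of a
\(C^*\)-algebra evenly. It has played a leading part in work on the
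Toms--Winter conjecture \cite{CETW}, which is now a theorem
\cite{OpenAI,Thiel,EHSSTW}. The property is not automatic for simple nuclear
algebras: Toms constructed a simple AH algebra of quadratic dimension growth
without it \cite{Toms26}. Kessinger and Toms then proved that it holds for
every separable unital ASH algebra with subquadratic growth and no
finite-dimensional representations \cite[Theorem~1.2]{KT}. Their proof uses
transversality over the base spaces of the building blocks, and their
hypothesis is a condition on a presentation. Here we show that the quadratic
threshold is intrinsic, that it governs nuclear algebras which come with no
building blocks at all, and that it is exact.

Throughout the paper, \(A\) is a unital \(C^*\)-algebra whose set \(T(A)\) of
tracial states is nonempty. We regard \(x\in A^m\) as a column and put
\(|x|=(x^*x)^{1/2}\in A\) and
\(\|x\|_{2,T(A)}=\sup_{\tau\in T(A)}\tau(x^*x)^{1/2}\). The \emph{nullity} of
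\(x\) at a trace \(\tau\) is
\[
        \nu_\tau(x)=1-d_\tau(|x|),
        \qquad\text{where } d_\tau(a)=\lim_{k}\tau(a^{1/k}).
\]
This is the trace of the common kernel of the entries of \(x\).

\begin{defn}\label{def:qd}
For \(m\in\N\), let \(\kappa_m(A)\) be the infimum of those \(\kappa>0\) for
which
\[
        \{x\in A^m:\nu_\tau(x)\leq\kappa\text{ for all }\tau\in T(A)\}
\]
is \(\|\cdot\|_{2,T(A)}\)-dense in \(A^m\). The \emph{quadratic dimension}
of \(A\) is
\[
        \qd(A)=\liminf_{m\to\infty}\,2m\,\kappa_m(A)\in[0,\infty].
\]
\end{defn}

The normalization comes from matrices. The complex \(mr\times r\) matrices
with kernel of dimension at least \(\kappa r\) form a set of real codimension
about \(2m\kappa r^2\) when \(m\) is large. A column over \(C(X,M_r)\) can be
moved off this set once \(2m\kappa\) exceeds \(\dim(X)/r^2\). Thus \(\qd\) is
a version of the ratio \(\dim(X)/r^2\) which makes no reference to \(X\) or
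\(r\). Write \(A^{\U}\) for the uniform tracial ultrapower. Our main theorem
is the following.

\begin{thm}\label{thm:main}
Let \(A\) be separable, unital and nuclear, with \(T(A)\neq\emptyset\) and no
nonzero finite-dimensional representations. The following are equivalent.
\begin{enumerate}[(1)]
\item \(A\) has uniform property \(\Gamma\).
\item \(\kappa_m(A)=0\) for every \(m\).
\item \(\qd(A)=0\).
\item \(\inf_m m\,\kappa_m(A)=0\).
\item There are unitaries \(u_k\in A\) such that
      \(\sup_{\tau\in T(A)}|\tau(au_k)|\to0\) for every \(a\in A\).
\item \(A^{\U}\) has real rank zero.
\end{enumerate}
\end{thm}
\noindent
So there is a gap: either all the numbers \(\kappa_m(A)\) vanish, or
\(\kappa_m(A)\geq c/m\) for some \(c>0\) and all \(m\). Finite-dimensional
representations must be excluded, as they obstruct (1). Nuclearity is used
only through the hyperfiniteness of the algebras \(\pi_\tau(A)''\), and the
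theorem holds under that weaker hypothesis. The next result shows that
Theorem~\ref{thm:main} contains \cite[Theorem~1.2]{KT}.

\begin{thm}\label{thm:rsh}
Let \(A=\varinjlim A_n\) be a unital inductive limit of recursive
subhomogeneous \textup{(}RSH\textup{)} algebras, where \(A_n\) has blocks
\(C(X_{n,j},M_{r_{n,j}})\). Then
\[
        \qd(A)\leq\liminf_{n\to\infty}\ \max_j\frac{\dim X_{n,j}}{r_{n,j}^2}.
\]
\end{thm}

Stable rank, real rank and radius of comparison measure dimension on the
linear scale \(\dim(X)/r\), far below the threshold. One therefore expects
that finiteness of any of them forces uniform property \(\Gamma\), and this
is so.

\begin{cor}\label{cor:ranks}
Let \(A\) be as in Theorem~\ref{thm:main}. If \(A\) has finite stable rank,
finite real rank, or finite radius of comparison, then \(A\) has uniform
property \(\Gamma\).
\end{cor}
\noindent
The bottom values were known for simple algebras. Fu showed that stable rank
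one gives a tracial ultrapower of real rank zero \cite{Fu}. Vaccaro deduced
uniform property \(\Gamma\) in the presence of tracially locally finite
nuclear dimension \cite{Vaccaro}, and \cite{OpenAI} replaces that hypothesis
by nuclearity, which also settles the case of real rank zero. The case of
strict comparison is part of the solution of the Toms--Winter conjecture.
Corollary~\ref{cor:ranks} shows that all three invariants are infinite for
the algebra of \cite{Toms26}.

\begin{cor}\label{cor:crossed}
Let a countably infinite amenable group \(G\) act freely on a nonempty
compact metrizable space \(X\). Then \(C(X)\rtimes G\) has uniform property
\(\Gamma\). More generally, if \(G\) acts on a separable unital nuclear
\(C^*\)-algebra \(C\) with a trace, and every trace on \(C\rtimes G\) factors
through the canonical expectation onto \(C\), then \(C\rtimes G\) has uniform
property \(\Gamma\).
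\end{cor}
\noindent
The first statement was proved by Kerr and Szab\'o for actions with the small
boundary property \cite{KS}, and by Vaccaro for minimal actions with the
uniform Rokhlin property \cite{Vaccaro}. In the second statement \(C\) itself
need not have uniform property \(\Gamma\).

Behind these results is an inequality which needs neither nuclearity nor
separability. Let \(\kappa_{\sa}(A)\) be the infimum of those \(t>0\) for
which the self-adjoint elements with nullity at most \(t\) at every trace are
\emph{norm} dense in \(A_{\sa}\).

\begin{thm}\label{thm:quant}
If \(A\) has no nonzero finite-dimensional representations, then
\[
        \kappa_{\sa}(A)\leq4\sqrt{m\,\kappa_m(A)}
\]
for every \(m\in\N\). In particular, \(\kappa_{\sa}(A)^2\leq8\qd(A)\).
\end{thm}
\noindent
This is an abstract form of the bound \(\sqrt{\dim X}/r\) for spectral
multiplicities in \cite{KT}. Apart from the constant it cannot be improved,
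even when the trace simplex is Bauer.

\begin{thm}\label{thm:sharp}
There is a separable unital ASH algebra \(A\), with no nonzero
finite-dimensional representations and with \(T(A)\) a Bauer simplex, such
that for all \(n\)
\[
        \kappa_{\sa}(M_n(A))\geq\frac1n
        \qquad\text{and}\qquad
        \frac1{8n^2}\leq\qd(M_n(A))\leq\frac1{n^2}.
\]
The uniform tracial completion of \(A\) is a nontrivial \(W^*\)-bundle all of
whose fibers are the hyperfinite \(\mathrm{II}_1\) factor.
\end{thm}
\noindent
The triviality question for such bundles goes back to Ozawa \cite{Ozawa}, and
we are not aware of an earlier nontrivial example. We do not know whether the
constant \(8\) in Theorem~\ref{thm:quant} can be lowered to \(1\).

Our main tool is a substitute for transversality. Suppose that a self-adjoint
element \(s\) is nearly zero on a corner of trace \(t\). Near a given trace we
divide that corner into \(N\times N\) matrix entries. The hypothesis on
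\(\kappa_m\) supplies columns supported on one diagonal entry, each of mass
about \(t/N\), and each making a nonobtuse angle with a column of our choice.
They all lie in \(A^m\), which has total mass \(m\), so any \(2mN/t\) or so of
them must overlap. We store the overlaps in the off-diagonal entries of the
corner and add them to \(s\); the angle condition prevents cancellation. The
number of overlaps to be stored at one time is linear in \(N\), while the
number of entries is quadratic in \(N\). This is the source of the threshold.

The implication (6)\(\Rightarrow\)(1) of Theorem~\ref{thm:main} is not new.
It is due to Vaccaro \cite{Vaccaro} and to Kessinger and Toms
\cite[Theorem~2.6]{KT} under tracially locally finite nuclear dimension. For
nuclear algebras it is due to OpenAI \cite{OpenAI}, where it is stated in the
simple case and derived from a finite-set theorem which does not need
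simplicity; see also \cite{EHSSTW}. We include a short proof of the form we
use. The new implications are those leading to (6).

Section~\ref{sec:prelim} isolates the angle condition as property \((D)\) and
verifies it in three situations. Section~\ref{sec:avoid} proves
Theorem~\ref{thm:quant}, and Section~\ref{sec:bridge} passes from real rank
zero to uniform property \(\Gamma\). Theorem~\ref{thm:main} and its
corollaries are proved in Section~\ref{sec:main}. Section~\ref{sec:rsh}
treats RSH limits, and Section~\ref{sec:sharp} constructs the example.

\section{Uniform tracial ultrapowers and property
\texorpdfstring{\((D)\)}{(D)}}\label{sec:prelim}

\subsection{Uniform tracial ultrapowers}

We write \(\|a\|_{p,\tau}=\tau(|a|^p)^{1/p}\) for \(p=1,2\), and drop \(\tau\)
when it is clear. For \(h\geq0\), the hereditary subalgebra generated by
\(h\) is \(\her(h)\). The set of positive contractions is \(A_{1,+}\).

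Let \(\U\) be a free ultrafilter on \(\N\). The algebra \(A^{\U}\) is the
quotient of \(\ell^\infty(A)\) by the sequences with
\(\lim_{\U}\|a_k\|_{2,T(A)}=0\). We suppress the map \(A\to A^{\U}\) given by
constant sequences. A \emph{limit trace} on \(A^{\U}\) is one of the form
\((a_k)\mapsto\lim_{\U}\tau_k(a_k)\) with \(\tau_k\in T(A)\). A separable
algebra \(A\) has \emph{uniform property \(\Gamma\)} if for each \(n\) there
are projections \(p_1,\dots,p_n\in A^{\U}\cap A'\) with sum \(1\) such that
\(\tau(ap_i)=\tau(a)/n\) for all \(a\in A\), all \(i\), and all limit traces
\(\tau\).

Suppose that a strict inequality involving the traces of finitely many
elements of \(A^{\U}\) holds at every limit trace. Then for \(\U\)-almost all
\(k\) it holds for the \(k\)-th terms of representing sequences at every
\(\tau\in T(A)\). Otherwise a choice of bad traces \(\tau_k\) would give a
bad limit trace.

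\subsection{Local matrix units}

The next lemma is a standard lifting argument; compare
\cite[Lemma~1.1]{HKW}.

\begin{lem}\label{lem:lift}
Let \(C\subseteq A\) be a \(C^*\)-subalgebra, let \(\tau\in T(A)\), and let
\(F\) be a finite-dimensional \(*\)-subalgebra of the strong closure of
\(\pi_\tau(C)\). For every \(\eta>0\) there are completely positive
contractions \(\varphi,\psi\colon F\to C\) such that, for \(x,y\in F\),
\[
        \varphi(x)\psi(y)=\psi(xy)=\psi(x)\varphi(y),
\]
and such that \(\pi_\tau(\varphi(y))\) and \(\pi_\tau(\psi(y))\) are within
\(\eta\|y\|\) of \(y\) in \(\|\cdot\|_{2,\tau}\).
\end{lem}

\begin{proof}
The bounded sequences \((c_k)\) in \(C\) for which \(\pi_\tau(c_k)\)
converges in \(\|\cdot\|_{2,\tau}\) form a \(C^*\)-algebra. By Kaplansky's
density theorem, the limit map is a \(*\)-homomorphism of this algebra onto
the strong closure of \(\pi_\tau(C)\). The cone \(C_0((0,1])\otimes F\) is
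projective \cite{Loring}, so \(f\otimes y\mapsto f(1)y\) lifts to a sequence
of \(*\)-homomorphisms \(\rho_k\) from the cone to \(C\). Choose
\(f_0,f_1\in C_0((0,1])_{1,+}\) with \(f_0(1)=1\) and \(f_1f_0=f_0\). Take
\(\varphi(y)=\rho_k(f_1\otimes y)\) and \(\psi(y)=\rho_k(f_0\otimes y)\) with
\(k\) large.
\end{proof}

An \emph{\(N\)-frame} in \(\her(h)\) consists of a positive contraction \(e\)
and contractions \(v_1,\dots,v_N\), all in \(\her(h)\), such that
\(v_k^*v_le=\delta_{kl}e\). For \(y,y'\in\her(e)\) and every
\(\tau\in T(A)\) we then have
\begin{equation}\label{eq:orth}
        \tau\big((v_kyv_l^*)^*(v_{k'}y'v_{l'}^*)\big)
        =\delta_{kk'}\delta_{ll'}\,\tau(y^*y').
\end{equation}

\begin{lem}\label{lem:frame}
Suppose that \(A\) has no nonzero finite-dimensional representations. For
\(h\in A_+\), \(\tau\in T(A)\), \(N\in\N\) and \(\eta>0\), there is an
\(N\)-frame in \(\her(h)\) with \(\tau(e)>d_\tau(h)/N-\eta\).
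\end{lem}

\begin{proof}
A type \(\mathrm I\) summand of the finite von Neumann algebra
\(M=\pi_\tau(A)''\) would give a finite-dimensional representation of \(A\).
So \(M\) is of type \(\mathrm{II}_1\). The strong closure of
\(\pi_\tau(\her(h))\) is \(qMq\), where \(q\) is the support of
\(\pi_\tau(h)\). If \(q=0\), take the zero frame. Otherwise \(qMq\) contains
a unital copy of \(M_N\). Apply Lemma~\ref{lem:lift} to it, and put
\(e=\psi(e_{11})\) and \(v_k=\varphi(e_{k1})\).
\end{proof}

\subsection{Property \texorpdfstring{\((D)\)}{(D)}: a supply of directions}

\begin{defn}\label{def:D}
Let \(m\in\N\), \(0<\alpha\leq1\) and \(\kappa>0\). We say that \(A\) has
\emph{property \(D(m,\alpha,\kappa)\)} if for all \(b\in A^m\),
\(e\in A_{1,+}\) and \(\varepsilon>0\) there is a contraction
\(z\in\overline{A^me}\) such that
\[
        \re\tau(b^*z)\geq-\varepsilon
        \quad\text{and}\quad
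        \tau(z^*z)\geq\alpha\tau(e)-\kappa,
        \qquad\tau\in T(A).
\]
\end{defn}

\begin{lem}\label{lem:D}
\begin{enumerate}[(a)]
\item If \(\kappa>\kappa_m(A)\), then \(A\) has \(D(m,1,\kappa)\).
\item If \(A\) contains unitaries as in
      Theorem~\textup{\ref{thm:main}(5)}, then \(A\) has \(D(1,1,\kappa)\)
      for every \(\kappa>0\).
\item If \(A\) has real rank less than \(m\), then \(A\) has
      \(D(m,\frac1{4m},\kappa)\) for every \(\kappa>0\).
\end{enumerate}
\end{lem}

\begin{proof}
Let \(b\), \(e\) and \(\varepsilon\) be given.

(a) Choose \(x\in A^m\) with \(\|x-be^{1/2}\|_{2,T(A)}<\varepsilon\) and
\(\nu_\tau(x)<\kappa\) for all \(\tau\). For \(\beta>0\) consider the
contraction \(y=x(x^*x+\beta)^{-1/2}\). As \(\beta\) decreases to \(0\), the
continuous function \(\tau\mapsto\tau(y^*y)\) increases to \(d_\tau(|x|)\).
By compactness of \(T(A)\) we can fix \(\beta\) with \(\tau(1-y^*y)<\kappa\)
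for all \(\tau\). Put \(z=ye^{1/2}\). Then \(\tau(z^*z)\geq\tau(e)-\kappa\).
Since \(x^*y\geq0\),
\[
        \re\tau(b^*z)=\re\tau\big((be^{1/2})^*y\big)
        \geq\tau(x^*y)-\varepsilon\geq-\varepsilon.
\]

(b) Take \(z=u_ke^{1/2}\) with \(k\) large.

(c) Put \(f=(e-\kappa/2)_+^{1/2}\) and \(g=\min\{1,2e/\kappa\}\), so that
\(gf=f\). By the definition of real rank \cite{BP}, there are self-adjoint
\(c_1,\dots,c_m\) with \(\|c_i-\re(b_ig)\|<\varepsilon/m\) such that
\(c=\sum_ic_i^2\) is invertible. For \(\beta>0\) define
\[
        w=f(fcf+\beta)^{-1/2}f\geq0,\qquad
        x_i=c_iw,\qquad y_i=x_i+x_i^*.
\]
The column \(x\) satisfies
\(f^2-x^*x=\beta f(fcf+\beta)^{-1}f\), which is positive and has norm at most
\(\beta\|c^{-1}\|\). So \(x\) is a contraction, and for small \(\beta\) we
have \(\tau(x^*x)\geq\tau(e)-\kappa\) for all \(\tau\). Put
\(z=yg/(2\sqrt m)\), a contraction in \(\overline{A^me}\). Since \(y_i\) is
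self-adjoint of norm at most \(2\),
\[
        \re\tau(b^*yg)=\sum_i\tau\big(\re(b_ig)y_i\big)
        \geq\sum_i\tau(c_iy_i)-2\varepsilon
        =2\sum_i\tau(c_iwc_i)-2\varepsilon\geq-2\varepsilon.
\]
Hence \(\re\tau(b^*z)\geq-\varepsilon\). Next, \(xg=x\) gives
\[
        \tau(x^*yg)=\tau(x^*x)+\sum_i\tau(w\,c_iwc_i)\geq\tau(x^*x).
\]
By Cauchy--Schwarz, \(\|yg\|_{2,\tau}\geq\|x\|_{2,\tau}\). Therefore
\(\tau(z^*z)\geq(\tau(e)-\kappa)/(4m)\).
\end{proof}

\section{Rank avoidance without a base space}\label{sec:avoid}

In this section \(A\) has no nonzero finite-dimensional representations.

\subsection{Moving mass away from zero}

The essential feature of the next proposition is that \(\gamma\) does not
depend on \(s_0\). The overlap estimate \eqref{eq:overlap} in its proof is
the Cauchy--Schwarz argument familiar from Khintchine's recurrence theorem.

\begin{prop}\label{prop:round}
Suppose that \(A\) has \(D(m,\alpha,\kappa)\), and let \(0<t\leq1\) satisfy
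\(16m\kappa<\alpha^2t^2\). There is \(\gamma\in(0,1)\) with the following
property. Let \(s_0\in A\) be a self-adjoint contraction, put
\(h=(1-|s_0|/\gamma)_+\), and let \(\varepsilon>0\). Then there is a
self-adjoint contraction \(s\in A\) such that
\begin{enumerate}[(a)]
\item \(s-s_0\in\her(h)\);
\item \(\tau(s^2)\geq\tau(s_0^2)-\varepsilon\) for every \(\tau\in T(A)\);
\item \(\tau(s^2)\geq\tau(s_0^2)+\gamma^2\) for every \(\tau\in T(A)\) with
      \(\tau(h)\geq t\).
\end{enumerate}
\end{prop}

\begin{proof}
Set
\[
        N=\Big\lfloor\frac{6m}{\alpha t}\Big\rfloor+2,\qquad
        n=\frac{N(N-1)}2,\qquad
        \mu=\frac{\alpha t}{2N},\qquad
        \gamma=\frac{(2n)^{-3/2}}6.
\]
Since \(N-1>6m/(\alpha t)\) and \(N\leq8m/(\alpha t)\), we have
\begin{equation}\label{eq:count}
        n\mu>\frac{3m}2
        \qquad\text{and}\qquad
        \kappa<\frac{\alpha^2t^2}{16m}\leq\mu.
\end{equation}
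Enumerate the pairs \((k,l)\) with \(1\leq k<l\leq N\) as
\((k_1,l_1),\dots,(k_n,l_n)\).

Let \(s_0\) and \(\varepsilon\) be given. We may assume that
\(\varepsilon\leq\gamma^2\) and that the compact set
\(K=\{\tau\in T(A):\tau(h)\geq t\}\) is nonempty. We have
\(\alpha t/N-\kappa>\mu\). So Lemma~\ref{lem:frame} gives, for each
\(\tau\in K\), an \(N\)-frame in \(\her(h)\) with
\begin{equation}\label{eq:good}
        \alpha\tau(e)-\kappa>\mu.
\end{equation}
This is an open condition on \(\tau\). Hence there is a finite list of \(L\)
frames such that each \(\tau\in K\) satisfies \eqref{eq:good} for at least
one of them.

\emph{The construction.} Starting from \(s_0\), we take the frames in turn
and make \(n\) modifications for each. Consider step \(j\) for the frame
\((e,v_1,\dots,v_N)\). We have a current self-adjoint contraction \(s'\) with
\(s'-s_0\in\her(h)\), and contractions
\(z_1,\dots,z_{j-1}\in\overline{A^me}\) from the earlier steps for this
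frame. Put \(d=(1-|s'|)^{1/2}\), and for \(z\in\overline{A^me}\) put
\[
        x(z)=\sum_{i<j}\big(v_{k_i}\,z_i^*z\,v_{l_i}^*
        +v_{l_i}\,z^*z_i\,v_{k_i}^*\big)\in\her(h)_{\sa}.
\]
For every trace \(\tau\),
\[
        \tau\big(s'd\,x(z)\,d\big)=\re\tau(b^*z),
        \qquad\text{where }
        b^*=2\sum_{i<j}v_{l_i}^*\,ds'd\,v_{k_i}z_i^*.
\]
The column \(b\) does not depend on \(\tau\). Property \(D(m,\alpha,\kappa)\)
therefore gives a contraction \(z_j\in\overline{A^me}\) such that, with
\(x_j=x(z_j)\),
\[
        \tau(s'dx_jd)\geq-\frac{\varepsilon}{L},
        \qquad
        \tau(z_j^*z_j)\geq\alpha\tau(e)-\kappa,
        \qquad\tau\in T(A).
\]
Replace \(s'\) by \(s'+\Delta\), where \(\Delta=(2n)^{-1}dx_jd\). Since
\(\|x_j\|\leq2n\), we have \(-(1-|s'|)\leq\Delta\leq1-|s'|\), so
\(s'+\Delta\) is a self-adjoint contraction. The element \(s_0\) multiplies
\(\her(h)\) into itself, hence so do \(s'\) and \(d\). Thus
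\(\Delta\in\her(h)\). Moreover,
\begin{equation}\label{eq:step}
        \tau\big((s'+\Delta)^2\big)
        \geq\tau(s'^2)+\tau(\Delta^2)-\frac{\varepsilon}{nL},
        \qquad\tau\in T(A).
\end{equation}
Let \(s\) be the result of all \(nL\) steps. Then (a) holds, and (b) follows
from \eqref{eq:step}.

\emph{The columns overlap.} Fix \(\tau\in K\) and a frame satisfying
\eqref{eq:good}. Let \(z_j\) and \(x_j\) be the elements constructed for that
frame. Put \(W=\sum_jz_jz_j^*\in M_m(A)\) and
\(\tau_m=\tau\otimes\operatorname{Tr}\). By \eqref{eq:count},
\[
        M:=\tau_m(W)=\sum_j\tau(z_j^*z_j)\geq n\mu>\frac{3m}2.
\]
Each \(z_i^*z_j\) lies in \(\her(e)\), so \eqref{eq:orth} gives
\(\tau(x_j^2)=2\sum_{i<j}\|z_i^*z_j\|_2^2\). Cauchy--Schwarz gives
\(\tau_m(W^2)\geq M^2/m\). Hence
\begin{equation}\label{eq:overlap}
        \sum_{j=1}^n\tau(x_j^2)
        =\tau_m(W^2)-\sum_{j=1}^n\tau\big((z_j^*z_j)^2\big)
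        \geq\frac{M^2}m-M\geq\frac34.
\end{equation}
We may therefore fix \(j\) with \(\|x_j\|_2\geq(2n)^{-1/2}\).

\emph{Proof of \textup{(c)}.} Suppose that
\(\tau(s^2)<\tau(s_0^2)+\gamma^2\). Let \(s'\), \(d\) and \(\Delta\) belong
to the step just selected. By \eqref{eq:step},
\[
        \tau(s'^2)\leq\tau(s^2)+\varepsilon\leq\tau(s_0^2)+2\gamma^2.
\]
Work in \(\pi_\tau(A)''\), and let \(q\) be the support of \(h\), that is,
the spectral projection of \(s_0\) for \((-\gamma,\gamma)\). Since
\(s'-s_0\in\her(h)\), the projection \(q\) commutes with \(s'\) and
\((1-q)s'=(1-q)s_0\). Consequently
\[
        \tau(qs'^2)=\tau(qs_0^2)+\tau(s'^2)-\tau(s_0^2)\leq3\gamma^2.
\]
As \(0\leq1-d\leq|s'|\), this gives \(\|q(1-d)\|_2\leq2\gamma\). Now
\(x_j=qx_jq\), so \(\|dx_jd-x_j\|_2\leq4\gamma\|x_j\|\leq8n\gamma\), and
\[
        \|\Delta\|_2\geq(2n)^{-3/2}-4\gamma=2\gamma.
\]
Summing \eqref{eq:step} over all steps yields
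\(\tau(s^2)\geq\tau(s_0^2)+4\gamma^2-\varepsilon\geq\tau(s_0^2)+3\gamma^2\),
a contradiction.
\end{proof}

\subsection{Iteration}

\begin{thm}\label{thm:avoid}
Suppose that \(A\) has \(D(m,\alpha,\kappa)\), and let
\(t'>4\sqrt{m\kappa}/\alpha\). For every \(a\in A_{\sa}\) and
\(\varepsilon>0\) there are \(a'\in A_{\sa}\) and a self-adjoint contraction
\(s\in A\) such that
\[
        \|a-a'\|\leq2\varepsilon,\qquad
        a'^2\geq\varepsilon^2s^2,\qquad
        \sup_{\tau\in T(A)}\tau(1-s^2)\leq t'.
\]
In particular, \(\nu_\tau(a')\leq t'\) for every \(\tau\in T(A)\).
\end{thm}

\begin{proof}
We may assume that \(t'<1\). Write \(t'=t+3\eta\) with \(\eta>0\) and
\(t>4\sqrt{m\kappa}/\alpha\), and let \(\gamma\) be given by
Proposition~\ref{prop:round}. Let \(\chi(u)=\max\{-1,\min\{u,1\}\}\). For
\(u\in[-1,1]\) we have \(\chi(2u)^2\geq u^2\) and
\begin{equation}\label{eq:scalar}
        1-u^2\leq\eta+\frac{\chi(2u)^2-u^2}{\eta\gamma^2}
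        +\Big(1-\frac{|\chi(2u)|}\gamma\Big)_+.
\end{equation}
Indeed, if \(|u|\geq1/2\) then \(\chi(2u)^2-u^2=1-u^2\). If \(|u|\leq1/2\),
use \(2|u|/\gamma\leq\eta+u^2/(\eta\gamma^2)\).

Fix an integer \(R>2/(\eta\gamma)^2\), and put
\(\varepsilon'=\min\{\eta/R,(\eta\gamma)^2/2\}\). Let
\(s^{(0)}=\chi(a/\varepsilon)\). Given \(s^{(k)}\), obtain \(s^{(k+1)}\) by
applying Proposition~\ref{prop:round} to \(s_0=\chi(2s^{(k)})\) with
tolerance \(\varepsilon'\). Put \(s=s^{(R)}\).

Fix \(\tau\), and write \(\lambda_k=\tau\big((s^{(k)})^2\big)\in[0,1]\). We
always have \(\lambda_{k+1}\geq\lambda_k-\varepsilon'\). Suppose that
\(1-\lambda_k\geq t+2\eta\). By \eqref{eq:scalar}, either
\(\tau(s_0^2)\geq\lambda_k+(\eta\gamma)^2\) or \(\tau(h)\geq t\). In both
cases \(\lambda_{k+1}\geq\lambda_k+(\eta\gamma)^2/2\). This cannot happen for
all \(k<R\). So \(1-\lambda_k<t+2\eta\) for some \(k<R\), and then
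\(1-\lambda_R\leq t+2\eta+R\varepsilon'\leq t'\).

Put \(a_\pm=(\pm a-\varepsilon)_+\). Then \(s^{(0)}a_\pm=\pm a_\pm\). If
\(s^{(k)}\) satisfies these relations, then so does \(s_0=\chi(2s^{(k)})\).
Hence \(ha_\pm=0\), and \(s^{(k+1)}\) satisfies them by
Proposition~\ref{prop:round}(a). Thus \(sa_\pm=\pm a_\pm\). The element
\(a'=a_+-a_-+\varepsilon s\) is within \(2\varepsilon\) of \(a\), and
\[
        a'^2=(a_+-a_-)^2+2\varepsilon(a_++a_-)+\varepsilon^2s^2
        \geq\varepsilon^2s^2.
\]
Finally, \(d_\tau(|a'|)\geq d_\tau(s^2)\geq\tau(s^2)\).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:quant}]
Combine Lemma~\ref{lem:D}(a) with Theorem~\ref{thm:avoid}, and let
\(\kappa\) decrease to \(\kappa_m(A)\).
\end{proof}

\begin{cor}\label{cor:rr0}
Suppose that \(\inf_mm\,\kappa_m(A)=0\), or that \(A\) has finite real rank,
or that \(A\) contains unitaries as in Theorem~\textup{\ref{thm:main}(5)}.
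Then \(A^{\U}\) has real rank zero.
\end{cor}

\begin{proof}
By Lemma~\ref{lem:D}, Theorem~\ref{thm:avoid} applies with every \(t'>0\).
Let \((a_k)\) be a bounded self-adjoint sequence and let \(\varepsilon>0\).
Apply the theorem to \(a_k\) with \(t'=1/k\) to obtain \(a_k'\) and \(s_k\).
Then \((s_k)^2=1\) in \(A^{\U}\). So \((a_k')\) is an invertible self-adjoint
element of \(A^{\U}\) within \(2\varepsilon\) of \((a_k)\).
\end{proof}

\section{The bridge to uniform property
\texorpdfstring{\(\Gamma\)}{Gamma}}\label{sec:bridge}

In this section \(A\) is separable and has no nonzero finite-dimensional
representations, and \(B=A^{\U}\) has real rank zero. We also assume that
\(\pi_\tau(A)''\) is hyperfinite for every \(\tau\in T(A)\). This holds when
\(A\) is nuclear \cite{Connes,Popa}.

The ingredients below have appeared before. Lemma~\ref{lem:indep} follows
\cite{Vaccaro,OpenAI}, and Lemma~\ref{lem:convex} is a tracial form of the
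convex approximations of \cite{HKW}. Small splittings with errors of order
\(\delta^{3/2}\), amplified by multiplication, are used in \cite{OpenAI} for
stably projectionless algebras.

\subsection{Independent projections}

\begin{lem}\label{lem:indep}
Let \(D\subseteq B\) be a unital finite-dimensional \(C^*\)-subalgebra,
\(\mathcal G\subset B\) a finite set, \(N\in\N\) and \(\varepsilon>0\). There
is a projection \(e\in B\cap D'\) with
\[
        |\tau(ce)-\tau(c)/N|<\varepsilon,
        \qquad c\in\mathcal G,\ \tau\in T(B).
\]
\end{lem}

\begin{proof}
The algebra \(B\) has real rank zero and, like \(A\), has no nonzero
finite-dimensional representations. So it contains a unital copy of
\(\bigotimes_1^\infty(M_2\oplus M_3)\) \cite[Corollary~7]{ER}. A projection
of rank one in each simple summand of the first \(k\) tensor factors is a
full projection \(q\in B\) with \(\tau(q)\leq2^{-k}\) for all \(\tau\). By
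\cite[Lemma~1.1]{Zhang}, any projection \(g\in B\) is an orthogonal sum of
projections \(g_1\precsim g_2\precsim\dots\precsim g_l\precsim q\). Adding
zeros at the start, assume that \(N\) divides \(l\). Then
\(g'=g_N+g_{2N}+\dots+g_l\) satisfies
\begin{equation}\label{eq:divide}
        g'\leq g,\qquad
        0\leq\tau(g')-\tau(g)/N\leq2^{-k},\qquad\tau\in T(B).
\end{equation}

Next let \(f\in B\) be a projection and let \(\mathcal G_0\) be a finite set
of self-adjoint elements of \(fBf\). Corners of \(B\) have real rank zero
\cite{BP}. Approximate the first element of \(\mathcal G_0\) by one with
finite spectrum, compress the second to each of the resulting spectral
projections, and continue. This gives projections \(f_j\) with sum \(f\) and
scalars \(\lambda_j(c)\) such that
\(\|f_jcf_j-\lambda_j(c)f_j\|<\varepsilon/3\) for \(c\in\mathcal G_0\).
Choose \(f_j'\leq f_j\) as in \eqref{eq:divide}, and put \(f'=\sum_jf_j'\).
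Then \(\tau(cf')\) is within \(\varepsilon/3\) of
\(\sum_j\lambda_j(c)\tau(f_j')\), and \(\tau(c)\) is within
\(\varepsilon/3\) of \(\sum_j\lambda_j(c)\tau(f_j)\). For \(k\) large it
follows that \(|\tau(cf')-\tau(c)/N|<\varepsilon\) for all
\(c\in\mathcal G_0\) and all \(\tau\).

Finally, let \((f^i_{kl})\) be matrix units for \(D\). We may assume that
\(\mathcal G\) consists of self-adjoint elements. Put
\(c^i=\sum_kf^i_{1k}cf^i_{k1}\). For projections \(e_i\leq f^i_{11}\), the
projection \(e=\sum_{i,k}f^i_{k1}e_if^i_{1k}\) commutes with \(D\), and
\[
        \tau(ce)-\tau(c)/N=\sum_i\big(\tau(c^ie_i)-\tau(c^i)/N\big).
\]
Choose the \(e_i\) by the preceding paragraph, with a smaller tolerance.
\end{proof}

\begin{lem}\label{lem:convex}
Let \(\mathcal F\subset A\) be a finite set of contractions and let
\(\eta>0\). There are unital finite-dimensional \(C^*\)-subalgebras
\(D_1,\dots,D_n\subseteq B\) and contractions \(a_l\in D_l\), for
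\(a\in\mathcal F\), such that
\[
        \frac1n\sum_{l=1}^n\sum_{a\in\mathcal F}\|a-a_l\|_{2,\tau}^2<\eta^2,
        \qquad\tau\in T(B).
\]
\end{lem}

\begin{proof}
First fix \(\tau\in T(B)\), and use the same letter for its restriction to
\(A\). Choose a unital finite-dimensional \(F\subseteq\pi_\tau(A)''\) and
contractions \(y_a\in F\) close to \(\pi_\tau(a)\) in \(\|\cdot\|_{2,\tau}\).
Let \((f^i_{kl})\) be matrix units for \(F\), and let
\(\varphi,\psi\colon F\to A\) be as in Lemma~\ref{lem:lift}. By real rank
zero, the hereditary subalgebra of \(B\) generated by \(\psi(f^i_{11})\)
contains projections \(p_i\) with \(\tau(p_i)\) exceeding any given number
less than \(\tau(\psi(f^i_{11}))\). The relations in Lemma~\ref{lem:lift}
show that
\[
        \theta(f^i_{kl})=\varphi(f^i_{k1})\,p_i\,\varphi(f^i_{1l})
\]
defines a \(*\)-homomorphism \(\theta\colon F\to B\) with
\(\theta(y)=\theta(1)\varphi(y)\). We can arrange that \(\tau(\theta(1))\) is
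as close to \(1\) as we wish. With suitable tolerances we then have
\(\sum_a\|a-\theta(y_a)\|_{2,\tau}^2<\eta^2\), and each \(\theta(y_a)\) lies
in the finite-dimensional algebra \(\theta(F)+\C1\).

For fixed \(\theta\) and \(y_a\), this sum is a continuous affine function on
\(T(B)\). By compactness there are finitely many such functions, say \(L\),
whose minimum is less than \(\eta^2\) everywhere. Together they map \(T(B)\)
onto a compact convex set disjoint from \([\eta^2,\infty)^L\). Separating the
two sets gives a convex combination of the functions which is less than
\(\eta^2\) everywhere. Make its weights rational and repeat terms.
\end{proof}

\subsection{Central splittings}

\begin{lem}\label{lem:small}
Let \(N\in\N\), put \(\delta=1/N\), and let \(C\subseteq B\) be a separable
\(C^*\)-subalgebra. There is a positive contraction \(p\in B\cap C'\) such
that, for all limit traces \(\tau\) and all \(c\in C\),
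\[
        |\tau(cp)-\delta\tau(c)|\leq7\delta^{3/2}\|c\|,
        \qquad
        \tau(p-p^2)\leq7\delta^{3/2}.
\]
\end{lem}

\begin{proof}
Let \(\mathcal F\subset A\) be a finite set of contractions and let
\(\eta>0\). We shall find \(p\in B_{1,+}\) such that, for all
\(\tau\in T(B)\) and \(a\in\mathcal F\),
\begin{equation}\label{eq:small}
        |\tau(ap)-\delta\tau(a)|<7\delta^{3/2},\qquad
        \tau(p-p^2)<7\delta^{3/2},\qquad
        \|[p,a]\|_{2,\tau}^2<10\eta.
\end{equation}
This suffices. Passing to a term of a representing sequence gives an element
of \(A_{1,+}\) satisfying \eqref{eq:small} on \(T(A)\). Lift a dense sequence
in the unit ball of \(C\) to sequences of contractions in \(A\). In
coordinate \(k\), apply the statement with \(\eta=1/k\) to the \(k\)-th terms
of the first \(k\) lifts.

Take \(D_l\) and \(a_l\) from Lemma~\ref{lem:convex}. Using
Lemma~\ref{lem:indep}, choose projections \(e_l\in B\cap D_l'\) for
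\(l=1,\dots,n\) in turn, so that
\(\tau(ce_l)\approx(\delta/n)\tau(c)\) whenever \(c\) is one of
\[
        1,\quad e_1,\dots,e_{l-1},\quad a,\quad|a-a_l|^2,\quad
        |(a-a_l)^*|^2\qquad(a\in\mathcal F).
\]
Here \(\approx\) means equality up to an error which is uniform in \(\tau\)
and as small as we please once \(n\) is fixed. The element \(P=\sum_le_l\)
satisfies
\[
        \tau(P)\approx\delta,\qquad
        \tau(aP)\approx\delta\tau(a),\qquad
        \tau(P^2)-\tau(P)\approx\delta^2(1-1/n).
\]
Let \(q\) be the support of \(P\) in \(\pi_\tau(B)''\). Then
\(\tau(q)\leq\sum_l\tau(e_l)=\tau(P)\), so
\(\|P-q\|_2^2\leq\tau(P^2)-\tau(P)\). Hence
\[
        \|P-q\|_1\leq\tau(q)^{1/2}\|P-q\|_2\leq2\delta^{3/2}.
\]
Put \(p=\sin^2(\pi P/2)\). Then \(p\leq q\), and
\(\cos^2(\pi u/2)\leq2|u-1|\) gives \(\|q-p\|_1\leq4\delta^{3/2}\). Thus
\(\|P-p\|_1\leq6\delta^{3/2}\) and
\(\tau(p-p^2)\leq\tau(q-p)\leq4\delta^{3/2}\). This proves the first two
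inequalities in \eqref{eq:small}.

Since \(e_l\) commutes with \(a_l\), Cauchy--Schwarz gives
\[
\begin{aligned}
        \|[P,a]\|_1
        &\leq\sum_l\|e_l\|_2\big(\|e_l(a-a_l)\|_2+\|(a-a_l)e_l\|_2\big)\\
        &\approx\frac{2\delta}n\sum_l\|a-a_l\|_2\leq2\eta.
\end{aligned}
\]
So \(\|[P,a]\|_1<3\eta\). We have
\(p=\frac12-\frac14(e^{i\pi P}+e^{-i\pi P})\) and
\(\|[e^{\pm i\pi P},a]\|_1\leq\pi\|[P,a]\|_1\). Therefore
\(\|[p,a]\|_1<5\eta\), and \(\|[p,a]\|_2^2\leq2\|[p,a]\|_1<10\eta\).
\end{proof}

\begin{prop}\label{prop:bridge}
Under the hypotheses of this section, \(A\) has uniform property \(\Gamma\).
\end{prop}

\begin{proof}
Fix \(n\geq2\), and let \(\delta=1/N\) be small. Choose \(p_1,p_2,\dots\) in
turn by applying Lemma~\ref{lem:small} to \(C^*(A,p_1,\dots,p_{j-1})\). The
elements \(r_0=1\) and \(r_j=(1-p_1)\cdots(1-p_j)\) form a decreasing
sequence of commuting positive contractions in \(B\cap A'\). By induction,
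for limit traces \(\tau\) and contractions \(a\in A\),
\[
        |\tau(ar_j)-(1-\delta)^j\tau(a)|\leq7j\delta^{3/2},
        \qquad
        \tau(r_j-r_j^2)\leq7j\delta^{3/2}.
\]
The second estimate uses \(xy(1-xy)\leq x(1-x)+y(1-y)\) for
\(x,y\in[0,1]\).

For \(0\leq i<n\), let \(j_i\) be the least \(j\) with
\((1-\delta)^j\leq1-i/n\). Then \(j_i\leq1+\delta^{-1}\log n\), and
\((1-\delta)^{j_i}\) is within \(\delta\) of \(1-i/n\). Put
\(h_i=r_{j_{i-1}}-r_{j_i}\) for \(1\leq i<n\), and \(h_n=r_{j_{n-1}}\). These
are positive elements of \(B\cap A'\) with sum \(1\). Since
\((x-y)(1-x+y)\leq x(1-x)+y(1-y)\) for \(0\leq y\leq x\leq1\), both
\(\tau(h_i-h_i^2)\) and \(\tau(ah_i)-\tau(a)/n\) are \(O(\delta^{1/2})\),
with a constant depending only on \(n\). As \(A\) is separable, a diagonal
argument with \(\delta\to0\) gives the required projections.
\end{proof}

\section{The main theorem and its applications}\label{sec:main}

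\subsection{Proof of the main theorem}

The implications (2)\(\Rightarrow\)(3)\(\Rightarrow\)(4) in
Theorem~\ref{thm:main} are trivial. Each of (4) and (5) implies (6) by
Corollary~\ref{cor:rr0}, and (6) implies (1) by
Proposition~\ref{prop:bridge}. It remains to deduce (5) and (2) from (1). The
latter is a weak form of the stable rank theorem of Evington and Tikuisis
\cite{ET}, and we prove it directly.

(1)\(\Rightarrow\)(5). Let \(p\in A^{\U}\) be a projection with
\(\tau(ap)=\tau(a)/2\) for all \(a\in A\) and all limit traces. Lift \(p\) to
self-adjoint elements \(p_k\). The unitaries \(u_k=e^{i\pi p_k}\) represent
\(1-2p\), so \(\lim_{\U}\sup_\tau|\tau(au_k)|=0\) for each \(a\in A\). By
separability, a subsequence satisfies (5).

(1)\(\Rightarrow\)(2). Perturbing only the first entry of a column shows that
\(\kappa_m(A)\leq\kappa_1(A)\). Let \(x\in A\), \(\varepsilon>0\) and
\(n\in\N\). Take \(p_1,\dots,p_n\) from uniform property \(\Gamma\), and put
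\(u=\sum_j\omega^jp_j\), where \(\omega=e^{2\pi i/n}\). Fix a limit trace
\(\tau\). In the GNS representation of \(A^{\U}\), let
\(q_j\in\pi_\tau(A)''\) be the kernel projection of \(x+\varepsilon\omega^j\).
The projection \(q_1\vee\dots\vee q_{j-1}\) is annihilated by
\(\prod_{i<j}(x+\varepsilon\omega^i)\), so it has trivial intersection with
\(q_j\). Hence \(\sum_j\tau(q_j)=\tau(q_1\vee\dots\vee q_n)\leq1\). The
kernel projection of \(x+\varepsilon u\) is \(\sum_jq_jp_j\), and
\(\tau(q_jp_j)=\tau(q_j)/n\) by normality. Thus
\(\nu_\tau(x+\varepsilon u)\leq1/n\).

Lift \(u\) to contractions \(w_k\in A\). Suppose that for every \(k\) there
is \(\tau_k\in T(A)\) with \(\nu_{\tau_k}(x+\varepsilon w_k)>2/n\). The
associated limit trace satisfies \(\tau(f(|x+\varepsilon u|))\leq1-2/n\) for
every continuous \(f\) with \(0\leq f\leq1\) and \(f(0)=0\). This contradicts
the preceding bound. So some \(x+\varepsilon w_k\) has nullity at most
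\(2/n\) at every trace, and \(\kappa_1(A)=0\). \qed

\subsection{Ranks and comparison}

\begin{proof}[Proof of Corollary~\ref{cor:ranks}]
If \(A\) has finite real rank, apply Corollary~\ref{cor:rr0} and
Theorem~\ref{thm:main}. If \(A\) has stable rank at most \(m\), then the left
invertible columns are norm dense in \(A^m\) \cite{Rieffel}. So
\(\kappa_m(A)=0\), and condition (4) holds.

Now suppose that \(A\) has finite radius of comparison \cite{Toms06}.
Quasitraces on \(A\) are traces \cite{Haagerup}. So there is \(r\) such that
\(a\precsim b\) whenever \(a,b\in M_\infty(A)_+\) satisfy
\(d_\tau(a)+r<d_\tau(b)\) for all \(\tau\in T(A)\). We show that the stable
rank is at most \(m\) for any integer \(m>r+2\). Let \(x\in A^m\) and
\(\varepsilon>0\), and put \(b=(\varepsilon^2-xx^*)_+\in M_m(A)\). Then
\(d_\tau(b)\geq m-d_\tau(xx^*)\geq m-1\), so \(1\precsim b\). Choose
\(w\in A^m\) with \(w^*bw=1\), and put \(y=b^{1/2}w\). Then \(y^*y=1\) and
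\(y^*xx^*y\leq\varepsilon^2\). Hence
\(y^*(x+2\varepsilon y)=y^*x+2\varepsilon\) is invertible, and
\(x+2\varepsilon y\) is left invertible.
\end{proof}

\subsection{Crossed products}

\begin{proof}[Proof of Corollary~\ref{cor:crossed}]
For a free action on \(X\), every trace on \(C(X)\rtimes G\) factors through
the canonical expectation \(E\). So it is enough to prove the second
statement. Since \(G\) is amenable, \(A=C\rtimes G\) is nuclear and has a
trace. Let \(u_k\) be the canonical unitaries associated with a sequence of
distinct elements of \(G\). For \(a\in A\),
\[
        \sup_{\tau\in T(A)}|\tau(au_k)|\leq\|E(au_k)\|\longrightarrow0,
\]
because \(E(au_k)\) is eventually zero when \(a\) has finite support. If
\(\pi\) were a finite-dimensional irreducible representation of \(A\), this
estimate at the normalized trace of \(\pi\) would give \(\pi(u_k)\to0\),
which is absurd. So Theorem~\ref{thm:main} applies, and its condition (5)
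holds.
\end{proof}

\section{Recursive subhomogeneous limits}\label{sec:rsh}

A unital RSH algebra is built from \(C(X_0,M_{r_0})\) by finitely many
pullbacks \(S\oplus_{C(Y,M_r)}C(X,M_r)\), where \(Y\) is a closed subset of a
finite-dimensional compact metrizable space \(X\) and
\(\phi\colon S\to C(Y,M_r)\) is unital \cite{Phillips}. The algebras
\(C(X,M_r)\) which occur are its \emph{blocks}. We adapt the induction of
\cite[Theorem~7.6]{KT} to columns, using the following standard form of
general position.

\begin{lem}\label{lem:gp}
Let \(V\) be a finite-dimensional real normed space, and let
\(\Sigma\subset V\) be a closed semialgebraic set of codimension greater than
\(\dim X\). Let \(f\colon X\to V\) be continuous with
\(f(Y)\cap\Sigma=\emptyset\). For every \(\varepsilon>0\) there is a
continuous \(g\colon X\to V\setminus\Sigma\) with \(g|_Y=f|_Y\) and
\(\|g-f\|<\varepsilon\).
\end{lem}

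\begin{proof}
Shrinking \(\varepsilon\), choose an open set \(O\supseteq Y\) such that
\(f(O)\) has distance at least \(\varepsilon\) from \(\Sigma\). Use a
partition of unity for a fine cover of multiplicity at most \(\dim X+1\) to
find \(f_1\) within \(\varepsilon/2\) of \(f\) whose range lies in a finite
union \(P\) of simplices of dimension at most \(\dim X\). The semialgebraic
set \(\Sigma-P\) has dimension less than \(\dim V\), so it omits some \(v\)
with \(\|v\|<\varepsilon/2\). Take \(g=(1-\chi)f+\chi(f_1+v)\), where
\(\chi\colon X\to[0,1]\) is continuous, zero on \(Y\), and one off \(O\).
\end{proof}

\begin{prop}\label{prop:rsh}
Let \(R\) be a unital RSH algebra whose blocks satisfy
\(\dim X\leq\theta r^2\), where \(\theta>0\). Let \(m\geq2\) and
\(\kappa=\theta/(2m-2)\). Then the columns \(x\) with
\(\nu_\tau(x)\leq\kappa\) for all \(\tau\in T(R)\) are norm dense in \(R^m\).
\end{prop}

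\begin{proof}
We may assume that \(\kappa<1\). The function \(\tau\mapsto\nu_\tau(x)\) is
affine and upper semicontinuous, so it attains its maximum at an extreme
trace. The extreme traces of \(R\) are normalized traces of irreducible
representations. It is therefore enough to arrange that
\begin{equation}\label{eq:ker}
        \dim\ker\pi(x)\leq\kappa\dim\pi
\end{equation}
for all irreducible \(\pi\). This inequality passes to direct sums.

For a block \(C(X,M_r)\), let \(j\) be the least integer exceeding
\(\kappa r\). Let \(\Sigma\) be the variety of complex \(mr\times r\)
matrices with kernel of dimension at least \(j\). Its real codimension is
\[
        2j\big((m-1)r+j\big)>2\kappa(m-1)r^2\geq\dim X.
\]
Lemma~\ref{lem:gp} with \(Y=\emptyset\) deals with the first block. For the
inductive step, let \(x=(s,f)\) be a column over
\(S\oplus_{C(Y,M_r)}C(X,M_r)\). Choose \(s'\in S^m\) close to \(s\) and
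satisfying \eqref{eq:ker}. Extend \(\phi(s'-s)\) to a function on \(X\) of
the same norm and add it to \(f\). The result equals \(\phi(s')\) on \(Y\),
where it misses \(\Sigma\) by \eqref{eq:ker} for the representations
\(\operatorname{ev}_y\circ\phi\). Lemma~\ref{lem:gp} gives a nearby \(f'\)
which misses \(\Sigma\) and still equals \(\phi(s')\) on \(Y\). Every
irreducible representation of the pullback factors through \(S\) or is a
point evaluation on \(X\). So \((s',f')\) satisfies \eqref{eq:ker}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:rsh}]
Let \(\theta\) exceed the right-hand side. Any column over \(A\) can be
approximated by a column from some \(A_n\) whose blocks satisfy
\(\dim X\leq\theta r^2\). Traces on \(A\) pull back to traces on \(A_n\), so
Proposition~\ref{prop:rsh} gives \(\kappa_m(A)\leq\theta/(2m-2)\) for
\(m\geq2\). Hence \(\qd(A)\leq\theta\).
\end{proof}

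\begin{rmk}
The proof only needs columns to be approximated in \(\|\cdot\|_{2,T(A)}\) by
columns over unital RSH subalgebras. So the local hypothesis of
\cite[Theorem~7.11]{KT} also gives \(\qd(A)=0\).
\end{rmk}

\section{Sharpness}\label{sec:sharp}

\subsection{The construction}

Let \(G_k=(\mathbb Z/2)^{2k}\) act freely on
\(Y_k=\prod_{j=1}^{2k}S^{2^{j-1}}\), the \(j\)-th generator acting by the
antipodal map of the \(j\)-th sphere. The quotient is
\(X_k=\prod_{j=1}^{2k}\mathbb{RP}^{2^{j-1}}\), of dimension \(4^k-1\). Let
\(G_k\) act on \(M_{2^k}=M_2^{\otimes k}\) as follows: generators \(2i-1\)
and \(2i\) conjugate the \(i\)-th tensor factor by
\(\left(\begin{smallmatrix}1&0\\0&-1\end{smallmatrix}\right)\) and
\(\left(\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\right)\), respectively.
Put
\[
        A_k=C\big([-1,1]\times Y_k,\,M_{2^k}\big)^{G_k},
\]
with the trivial action on the interval. Let \(A=\varinjlim A_k\), where the
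connecting maps send \(f\) to the pullback of \(f\otimes1_2\).

The algebra \(A_k\) consists of the sections of a locally trivial
\(M_{2^k}\)-bundle over the finite complex \([-1,1]\times X_k\), which has
dimension \(4^k\). Attaching cells one at a time gives an RSH decomposition
of \(M_n(A_k)\) with \(\dim X/r^2\leq1/n^2\) for every block. So \(A\) has no
nonzero finite-dimensional representations, and Theorem~\ref{thm:rsh} gives
\begin{equation}\label{eq:upper}
        \qd(M_n(A))\leq1/n^2.
\end{equation}
Traces on \(A_k\) correspond to probability measures on \([-1,1]\times X_k\).
Hence \(T(A)\) is the Bauer simplex of probability measures on
\(Z=[-1,1]\times\prod_{j\geq1}\mathbb{RP}^{2^{j-1}}\). The extreme trace
\(\tau_\zeta\) at \(\zeta\in Z\) factors through the fiber \(M_{2^\infty}\)
of \(A\) at \(\zeta\). Its GNS closure is the hyperfinite \(\mathrm{II}_1\)
factor \(\mathcal R\).

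\subsection{The obstruction}

Let \(W_k\to X_k\) be the real vector bundle associated with the
representation of \(G_k\) on the self-adjoint matrices of trace zero. The
following computation is the one behind Ramos's Borsuk--Ulam theorem for
products of spheres \cite{Ramos}.

\begin{lem}\label{lem:sw}
The top Stiefel--Whitney class of \(W_k\) is nonzero.
\end{lem}

\begin{proof}
The tensor products of Pauli matrices form a real basis of
\((M_{2^k})_{\sa}\) in which each character of \(G_k\) occurs exactly once,
and the trivial character corresponds to the identity matrix. We have
\[
        H^*(X_k;\mathbb F_2)
        =\mathbb F_2[x_1,\dots,x_{2k}]\big/
        \big(x_j^{2^{j-1}+1}:1\leq j\leq2k\big),
\]
and the top class of \(W_k\) is the product of all nonzero linear forms in
the \(x_j\). By Moore's determinant identity, this product equals
\[
        \det\big(x_i^{2^{j-1}}\big)_{i,j}
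        =\sum_{\sigma\in S_{2k}}\prod_ix_i^{2^{\sigma(i)-1}}.
\]
A term is nonzero only if \(\sigma(i)\leq i\) for all \(i\). So only the
identity permutation contributes, and it gives the generator of the top
cohomology group.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sharp}]
Let \(a\in A\) be the coordinate function of \([-1,1]\). We claim that every
\(a'\in A_{\sa}\) with \(\|a-a'\|<1\) has \(\tau_\zeta(a'^2)=0\) for some
\(\zeta\in Z\). If not, then \(\tau_\zeta(a'^2)\) is bounded below, and after
a small perturbation we may assume that \(a'\) is a nowhere vanishing element
of some \((A_k)_{\sa}\). Thus \(a'\) is a nowhere vanishing section of
\(\mathbb R\oplus W_k\) over \([-1,1]\times X_k\). Its scalar component is
positive at one end and negative at the other. Attach collars carrying the
linear homotopies to the constant sections \(1\) and \(-1\); these create no
zeros. Now glue the two ends, reversing the sign of the scalar component. We
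obtain a nowhere vanishing section of \(\mathcal L\oplus W_k\) over
\(S^1\times X_k\), where \(\mathcal L\) is the M\"obius bundle. But the top
Stiefel--Whitney class of this bundle is the product of \(w_1(\mathcal L)\)
with the class in Lemma~\ref{lem:sw}, which is nonzero. This proves the
claim.

Let \(b\in M_n(A)_{\sa}\) be within \(1/4\) of \(a\oplus1_{n-1}\). Its lower
right block \(b_{22}\) is invertible, and the Schur complement
\(a'=b_{11}-b_{12}b_{22}^{-1}b_{21}\) is self-adjoint and within \(1/3\) of
\(a\). We have \(b=g^*(a'\oplus b_{22})g\) with \(g\) invertible. By the
claim, \(b\) has nullity at least \(1/n\) at some tracial state of
\(M_n(A)\). So \(\kappa_{\sa}(M_n(A))\geq1/n\). Theorem~\ref{thm:quant} and
\eqref{eq:upper} give the bounds on \(\qd(M_n(A))\).

The uniform tracial completion of \(A\) is a \(W^*\)-bundle over \(Z\) with
fibers \(\mathcal R\) \cite{Ozawa}. If it were trivial, it would contain a
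self-adjoint unitary with trace zero in every fiber. A good enough
self-adjoint approximant from some \(A_k\), in the uniform \(2\)-norm, would
have nowhere vanishing traceless part. This would give a nowhere vanishing
section of \(W_k\), contrary to Lemma~\ref{lem:sw}.
\end{proof}

\end{document}
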